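\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\def\K{{\mathbb K}}
\def\leq{\leqslant}
\def\geq{\geqslant}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rad}{rad}

\title{Self-extensions of simple modules and the Extension Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Extension Conjecture says that a simple module $S$ over a finite dimensional algebra with $\Ext^1(S,S)\neq0$ has $\Ext^i(S,S)\neq0$ for infinitely many $i$. We show that it fails over every field $\K$: there is a one-dimensional module whose Yoneda algebra is $\K[\xi]/(\xi^3)$, with $\deg\xi=1$.

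More generally, we list all polynomials that occur as the series $\sum\dim\Ext^i(S,S)\,t^i$ of a one-dimensional module over a finite dimensional algebra. A polynomial $1+h_1t+h_2t^2+\cdots$ with non-negative integer coefficients occurs exactly when some finite dimensional local algebra has $h_1$ generators and at most $h_2$ relations.
\end{abstract}

\section{Introduction}

Self-extensions of simple modules are among the basic invariants of a finite dimensional algebra. If the algebra is given by a quiver with relations, then $\Ext^1(S,S)$ counts the loops at the vertex of $S$, and $\Ext^2(S,S)$ counts the relations which start and end there.

Three conjectures of increasing strength predict that a loop forces infinite homological behaviour. The no loop conjecture says that the global dimension is infinite. It follows from the work of Lenzing \cite{Le} and Igusa \cite{Ig}. The strong no loop conjecture says that $S$ itself has infinite projective dimension. Over algebraically closed fields it was proved by Igusa, Liu and Paquette \cite{ILP}. The third is the Extension Conjecture, see \cite{LM,ILP}.

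\begin{conjecture}\label{conj}
Let $S$ be a simple module over an Artin algebra. If $\Ext^1(S,S)\neq0$, then $\Ext^i(S,S)\neq0$ for infinitely many $i$.
\end{conjecture}

It has been confirmed for particular classes, notably monomial algebras \cite{GSZ} and special biserial algebras \cite{LM}. We are not aware of an earlier counterexample.

In what follows $\K$ is any field, and algebras are unital associative $\K$-algebras. For a one-dimensional left module $S$ over an algebra $A$ we put
$$
H_{A,S}(t)=\sum_{i\geq0}\dim\Ext^i_A(S,S)\,t^i.
$$
This is the Hilbert series of the {\it Yoneda algebra} $\Ext^*_A(S,S)$. Over an algebraically closed field, every simple module over a finite dimensional algebra becomes one-dimensional after a Morita equivalence.

Suppose that $A$ is finite dimensional and $e$ is a primitive idempotent with $eS\neq0$. We call $A_S=A/A(1-e)A$ the {\it local quotient} of $A$ at $S$. Its modules are the $A$-modules all of whose composition factors are $S$, so it does not depend on the choice of $e$. By a {\it local algebra} we mean a finite dimensional algebra $D$ with $D/\rad D=\K$. We write
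$$
m(D)=\dim\Ext^1_D(\K,\K),\qquad r(D)=\dim\Ext^2_D(\K,\K).
$$
These are the minimal numbers of generators and of relations of $D$ as a quotient of a non-commutative power series algebra. Our results are the following.

\begin{theorem}\label{main1}
There are a finite dimensional $\K$-algebra $A$ and a one-dimensional $A$-module $S$ such that $\Ext^*_A(S,S)\cong\K[\xi]/(\xi^3)$, where $\deg\xi=1$. In particular, Conjecture~$\ref{conj}$ is false over every field.
\end{theorem}

\begin{theorem}\label{main2}
Let $D$ be a local algebra and let $h=\sum h_it^i$ be a polynomial with non-negative integer coefficients. A finite dimensional algebra $A$ and a one-dimensional $A$-module $S$ with $A_S\cong D$ and $H_{A,S}=h$ exist if and only if
$$
h_0=1,\qquad h_1=m(D),\qquad h_2\geq r(D).
$$
If $h=1+m(D)t+r(D)t^2$, then the Yoneda algebra of every such $S$ is $\Ext_D^*(\K,\K)/\Ext_D^{\geq3}(\K,\K)$.
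\end{theorem}

Let $\rho(m)$ be the least value of $r(D)$ among local algebras with $m(D)=m$. Theorem~\ref{main2} gives the complete list of polynomial series.

\begin{corollary}\label{list}
A polynomial $\sum h_it^i$ with non-negative integer coefficients is the series of a one-dimensional module over a finite dimensional algebra if and only if $h_0=1$ and $h_2\geq\rho(h_1)$.
\end{corollary}

Since $r(D)\geq1$ for $D\neq\K$, a loop always forces $\Ext^2(S,S)\neq0$. Thus the vanishing in Theorem~\ref{main1} starts as early as it can.

Iyudu and Shkarin \cite{IS} disproved a conjecture from \cite{PP} by finding a Koszul algebra on three generators whose Yoneda algebra reaches degree four. Their resolutions are assembled from chains of right multiplications, in which each element generates the annihilator of the next. One of these chains stops, and another ends by repeating forever \cite[Section~4]{IS}. A similar chain appears in our construction. We begin with an eventually periodic chain of annihilators in a quadratic monomial algebra. Then we enlarge the algebra so that the chain acts as the differential of a prescribed complex of bimodules. A suitable complex cancels all but finitely many self-extensions of a simple module.

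The complex comes from an infinite dimensional algebra in which the desired module already exists. Fix $n\geq2$ and put
$$
O=\K[x],\qquad C=\K+x^nO,\qquad
B=\begin{pmatrix}C&x^nO\\ O&O\end{pmatrix},\qquad
f=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad e=1-f.
$$
We grade $B$ by the degree in $x$. Let $S=\K$ be the $B$-module on which a matrix acts by the constant term of its lower right entry, and let $T=S^*$ be the dual right module. The main technical point is the next lemma.

\begin{lemma}\label{key}
There are a finite dimensional graded quotient $\Lambda$ of $B$ by an ideal contained in $BfB$, and a complex
$$
L:\qquad\cdots\to L_2\to L_1\to L_0=\Lambda
$$
of graded $(B,\Lambda)$-bimodules, with differential $\partial$ of degree zero, having the following properties.
\begin{itemize}\itemsep=-1pt
\item[\rm(L1)] For $j\geq1$, $L_j$ is a finitely generated projective left $B$-module. Moreover, $\partial L_1$ is the image of $BfB$ in $\Lambda$.
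\item[\rm(L2)] There are integers $0=s_0\leq s_1\leq\cdots$ such that $L_j$ lives in degrees $\geq s_j$. For $j\geq4$, $L_{j+2}$ is $L_j$ with degrees raised by the constant $\omega=s_{j+2}-s_j$. Under these identifications $\partial_{j+2}=\partial_j$ for $j\geq5$.
\item[\rm(L3)] If $P'\to T$ is a projective resolution of the right $B$-module $T$, then the natural map $P'\otimes_BL\to T\otimes_BL_0=T$ is a quasi-isomorphism.
\end{itemize}
\end{lemma}

For $n=2$, $B$ is the Auslander order of the cusp. Its homological properties are well known, see \cite{BD,KY}. The idea that a truncated polynomial algebra can act, up to homotopy, on an object with Yoneda algebra $\K[\xi]/(\xi^3)$ occurs in the work of Efimov \cite{Ef}, for a different purpose. Lemma~\ref{key} is a strict and periodic relative of that idea. No result of these papers is needed in the proofs.

Section~2 attaches an algebra to a complex of bimodules and applies Lemma~\ref{key} to obtain the first counterexample. Section~3 contains the proof of Lemma~\ref{key}. In Section~4 we adjust the local quotient and the series, and finish the proofs of both theorems.

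Modules are left modules unless stated otherwise. Differentials lower the homological degree, and all gradings are non-negative. For any one-dimensional $A$-module $S$ we write $T=S^*$ and abbreviate $\Tor_i^A(T,S)$ to $\Tor_i^A$. The dual of this space is $\Ext^i_A(S,S)$.

\section{Admissible complexes}

Let $\Lambda$ be a finite dimensional algebra and let $S$ be a one-dimensional $\Lambda$-module. A complex $G:\ \cdots\to G_2\to G_1\to G_0=\Lambda$ of finite dimensional $\Lambda$-bimodules is called {\it admissible} if
\begin{itemize}\itemsep=-1pt
\item[(A1)] each $G_j$ is projective as a left module;
\item[(A2)] $\partial G_1$ annihilates $S$;
\item[(A3)] for some $p\geq2$ we have $G_{j+2}=G_j$ for $j\geq p-1$, and $\partial_{j+2}=\partial_j$ for $j\geq p$.
\end{itemize}
We attach a finite dimensional algebra $A(G)$ to such a complex.

Let $Q$ be the algebra with basis $e_0,\dots,e_p,q_1,\dots,q_{p+1}$ and the following multiplication. The $e_j$ are orthogonal idempotents with sum $1$. We extend the notation by $e_{j+2}=e_j$ for $j\geq p-1$ and $q_{j+2}=q_j$ for $j\geq p$, and require
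$$
q_j=e_jq_je_{j-1},\qquad q_iq_j=0.
$$
Then $e_0Q=\K e_0$, and $Qe_j$ has the basis $e_j,q_{j+1}$ for every $j\geq0$. This gives the chain of annihilators:
\begin{equation}\label{chain}
\text{for $j\geq1$ and $u\in Qe_j$,}\qquad uq_j=0\iff u\in Qq_{j+1}.
\end{equation}

Put $E=Q\otimes_\K\Lambda$ and $\Gamma=G_0\oplus\dots\oplus G_p$. We make $\Gamma$ a $(\Lambda,E)$-bimodule. On the right, $\Lambda$ acts as given, $e_j$ is the projection onto $G_j$, and $gq_j=\partial_jg$ for $g\in G_j$. This respects the relations of $Q$ by (A3) and $\partial^2=0$.

For $g\in\Gamma$ and $u\in Ee_0$ we have $gu\in\Gamma e_0=\Lambda$. Hence the $E$-bimodule $I=Ee_0\otimes_\Lambda\Gamma$ carries the associative multiplication
$$
(u\otimes g)(u'\otimes g')=u\otimes(gu')g'.
$$
It is compatible with both actions of $E$, so $E\oplus I$ is an algebra. The elements $u-u\otimes1$, where $u\in Ee_0$ and $1\in G_0$, form a two-sided ideal. Indeed, they form a left $E$-submodule and are annihilated by $I$ on the left. They are stable under right multiplication by $E$ and annihilated by $I$ on the right because $e_0E=e_0\Lambda$.

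We define $A=A(G)$ as the quotient of $E\oplus I$ by this ideal. It contains $E$ as a unital subalgebra and $I$ as an ideal, and
\begin{equation}\label{structure}
A/I=E/Ee_0,\qquad Ae_0=Ee_0=e_0\Lambda\oplus q_1\Lambda,\qquad Ie_j=Ae_0\otimes_\Lambda G_j.
\end{equation}
In particular, $e_0Ae_0=\Lambda$. For $1\leq j\leq p$ we have $e_0Ae_j=G_j$, so
$$
A/A(1-e_0)A=\Lambda/G_1q_1\Lambda=\Lambda/\partial G_1.
$$
By (A2), $S$ is therefore an $A$-module, and
\begin{equation}\label{locq}
A_S=(\Lambda/\partial G_1)_S.
\end{equation}

Let $P\to S$ be a projective resolution over $\Lambda$. We regard $P=G_0\otimes_\Lambda P$ as a subcomplex of $G\otimes_\Lambda P$. There is a $\Lambda$-linear chain map
$$
\psi:G\otimes_\Lambda P\to P
$$
which is the identity on $P$. It is constructed by induction on the total degree, as in the comparison theorem for resolutions. The modules $G_j\otimes_\Lambda P_i$ are projective by (A1), and the induction starts because $(\partial G_1)P_0\subseteq\ker(P_0\to S)$ by (A2).

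Condition (A2) also gives a splitting of complexes
$$
T\otimes_\Lambda G=T\oplus W,\qquad W=T\otimes_\Lambda(G/G_0).
$$
Let $\theta:W\otimes_\Lambda P\to T\otimes_\Lambda P$ be the restriction of $1\otimes\psi$.

\begin{proposition}\label{les}
For every choice of $\psi$ there is a long exact sequence
$$
\cdots\to H_i(W\otimes_\Lambda P)\xrightarrow{\ \theta_*\ }\Tor_i^\Lambda\to\Tor_i^A\to H_{i-1}(W\otimes_\Lambda P)\xrightarrow{\ \theta_*\ }\cdots
$$
\end{proposition}

\begin{proof}
Unmarked tensor products in this proof are over $\Lambda$. Consider the complex of $(A,\Lambda)$-bimodules
$$
Y:\qquad\cdots\xrightarrow{\ q_3\ }Ae_2\xrightarrow{\ q_2\ }Ae_1\xrightarrow{\ q_1\ }Ae_0,
$$
whose maps are right multiplications. By (\ref{structure}), the modules $Ie_j$ form a subcomplex $Y'=Ae_0\otimes G$. The quotient $Y/Y'$ is
$$
(\cdots\to Qe_2\to Qe_1\to0)\otimes_\K\Lambda.
$$
By (\ref{chain}), its only homology is a copy of $\Lambda$ in degree $1$, generated by $e_1$.

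Let $Z$ be the mapping cone of
$$
\alpha=(\text{inclusion},\,-1\otimes\psi):\ Y'\otimes P\longrightarrow(Y\otimes P)\oplus(Ae_0\otimes P).
$$
By (A1), all terms of $Z$ are projective $A$-modules. We claim that $Z$ is a resolution of $S$.

Since $\alpha$ is injective, $Z$ is quasi-isomorphic to the cokernel $Z'$ of $\alpha$. There is an exact sequence
$$
0\to Ae_0\otimes P\to Z'\to(Y/Y')\otimes P\to0.
$$
The left term has homology $(e_0\otimes S)\oplus(q_1\otimes S)$ in degree $0$ only, since $Ae_0$ is free over $\Lambda$ on the right. The right term has homology $e_1\otimes S$ in degree $1$ only. As $\psi$ is the identity on $P$, the connecting map sends $e_1\otimes s$ to $q_1\otimes s$. Hence $Z$ has homology only in degree $0$, where it is $S$. This proves the claim.

Now apply $T\otimes_A-$. We have $Te_j=0$ for $j\geq1$, so $T\otimes_AY=T$. Thus $\alpha$ becomes the map
$$
(T\otimes P)\oplus(W\otimes P)\to(T\otimes P)\oplus(T\otimes P),\qquad(v,w)\mapsto(v,-v-\theta w).
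$$
Its cone computes $\Tor^A_*$ and is homotopy equivalent to the cone of $\theta$. The required sequence is the homology sequence of the latter cone.
\end{proof}

We return to the algebra $B$ of the introduction.

\begin{lemma}\label{cusp}
We have $B/BfB=\K[x]/(x^n)$ and $H_{B,S}=1+t+t^2$. Every finite dimensional graded $B$-module has projective dimension at most $2$.
\end{lemma}

\begin{proof}
The ideal $BfB$ consists of the matrices in $B$ whose lower right entry lies in $x^nO$. This gives the first equality.

Identify $Bf$ with the columns having entries in $(C,O)$, and $Be$ with those having entries in $(x^nO,O)$. Then $Be\subset Bf$, and $S'=Bf/Be$ is one-dimensional, of projective dimension at most $1$. Consider the sequence
$$
0\to Be\to Be\oplus Bf\to Be\to S\to0,
$$
with the maps $w\mapsto(x^{n-1}w,-w)$ and $(v,w)\mapsto xv+x^nw$. The image of the second map is $(x^nO,xO)$, which is the kernel of $Be\to S$. A column $w\in Bf$ satisfies $x^{n-1}w\in Be$ exactly when $w\in Be$. Hence the sequence is exact.

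We have $T\otimes_BBf=0$ and $T\otimes_BBe=\K$. Since $n\geq2$, both differentials vanish after applying $T\otimes_B-$. Thus $H_{B,S}=1+t+t^2$. Finally, $B_0$ is the algebra of lower triangular $2\times2$ matrices, so every finite dimensional graded module has composition factors $S$ and $S'$ only.
\end{proof}

\begin{proposition}\label{base}
For every $n\geq2$ there are a finite dimensional graded algebra $A$ and a one-dimensional module $S$ such that $H_{A,S}=1+t+t^2$ and $A_S=\K[x]/(x^n)$ with $\deg x=1$.
\end{proposition}

\begin{proof}
Take $\Lambda$ and $L$ from Lemma~\ref{key} and put $G=\Lambda\otimes_BL$. By (L1) and (L2), $G$ is admissible with $p=5$. Let $A=A(G)$. By (\ref{locq}), (L1) and Lemma~\ref{cusp}, $A_S=\K[x]/(x^n)$.

To grade $A$, keep the grading of $\Lambda$, put $\deg q_j=s_j-s_{j-1}$, and lower all degrees in the summand $G_j$ of $\Gamma$ by $s_j$. By (L2), this makes $\Gamma$ a non-negatively graded $(\Lambda,E)$-bimodule. So $A$ is graded, and $\deg x=1$ in $A_S$.

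It remains to compute $\Tor_*^A$. We do so by choosing $\psi$ to be defined already over $B$. Put $M=L\otimes_\Lambda P$. It contains the subcomplex $P=L_0\otimes_\Lambda P$, and $M/P$ consists of projective $B$-modules by (L1). The induction used for $\psi$ gives a $B$-linear chain map $\varphi:M\to P$ which is the identity on $P$. Take $\psi=\Lambda\otimes_B\varphi$.

Let $P'\to T$ be a projective resolution over $B$, and put
$$
\mathcal H=H_*(P'\otimes_BM),\qquad\mathcal V=H_*(P'\otimes_BP)=\Tor_*^B.
$$
The retraction $\varphi$ gives $\mathcal H=\mathcal V\oplus\mathcal N$, where $\mathcal N$ is the kernel of $\varphi_*:\mathcal H\to\mathcal V$. The augmentation $P'\to T$ induces
$$
(\nu_1,\nu_2):\ \mathcal H\to H_*(T\otimes_BM)=\Tor_*^\Lambda\oplus H_*(W\otimes_\Lambda P).
$$
These maps have three properties.

First, $\nu_1$ is bijective. It is obtained by tensoring the quasi-isomorphism of (L3), which is right $\Lambda$-linear, with $P$.

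Second, $\nu_2$ is bijective on $\mathcal N$. Indeed, $\mathcal N$ maps isomorphically onto $H_*(P'\otimes_B(M/P))$. Since $M/P$ consists of projective modules, this space maps isomorphically onto $H_*(T\otimes_B(M/P))=H_*(W\otimes_\Lambda P)$.

Third, $\nu_1+\theta_*\nu_2$ vanishes on $\mathcal N$. This map is induced by the composite
$$
P'\otimes_BM\to T\otimes_BM\xrightarrow{\ 1\otimes\varphi\ }T\otimes_BP,
$$
which also factors through $1\otimes\varphi:P'\otimes_BM\to P'\otimes_BP$.

It follows that $\theta_*$ is injective, with image $\nu_1(\mathcal N)$. Its cokernel is isomorphic to $\mathcal H/\mathcal N\cong\mathcal V$. Proposition~\ref{les} now gives $\Tor_i^A\cong\Tor_i^B$ for all $i$, and Lemma~\ref{cusp} completes the proof.
\end{proof}

\section{Proof of Lemma~\ref{key}}

We first write down a periodic complex of $B$-bimodules with the property (L3). Then we make it finite dimensional by factoring out an exact subcomplex. Finally, we resolve it on the left.

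Choose $\ell\geq n$ not divisible by the characteristic of $\K$. Put
$$
z=x^\ell,\qquad d=x^{\ell+1},\qquad R=\K[z],\qquad\omega=\ell(\ell+1).
$$
Both $z$ and $d$ belong to $C$, and we view them as central elements of $B$. The $R$-modules $B$, $Bf$ and $fB$ are free of finite rank.

\medskip
{\bf Step 1: a periodic complex.} Put $N_0=B$ and $N_j=Bf\otimes_RfB$ for $j\geq1$. The elements
$$
u=d\otimes1-1\otimes d,\qquad u'=\sum_{i=0}^{\ell-1}d^i\otimes d^{\ell-1-i}
$$
act on $Bf\otimes_RfB$ as bimodule endomorphisms. They satisfy $uu'=0$, because $d^\ell\in R$. Let $\partial_1$ be the multiplication map. For $j\geq2$ let $\partial_j=u$ if $j$ is even and $\partial_j=u'$ if $j$ is odd. This defines a complex $N$.

Its differential has degree zero once the degrees in $N_j$ are raised by $\sigma_j$, where
$$
\sigma_0=\sigma_1=0,\qquad\sigma_2=\ell+1,\qquad\sigma_{j+2}=\sigma_j+\omega\quad(j\geq1).
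$$
For $j\geq1$, $N_j$ is a direct sum of copies of $Bf$ as a left module. Hence $N$ consists of projective left modules, and $T\otimes_BN=T$. Therefore
\begin{equation}\label{qis}
P'\otimes_BN\to T\quad\text{is a quasi-isomorphism.}
\end{equation}

\medskip
{\bf Step 2: a contracting homotopy.} Put $O'=\K[x^{\pm1}]$ and $\mathcal O=O'\otimes_{R[z^{-1}]}O'$. After inverting $z$, the complex $N$ becomes the complex of $2\times2$ matrices over
$$
\cdots\xrightarrow{\ u\ }\mathcal O\xrightarrow{\ u'\ }\mathcal O\xrightarrow{\ u\ }\mathcal O\xrightarrow{\ \mu\ }O',
$$
where $\mu$ is the multiplication. The element $d$ generates $O'$ over $R[z^{-1}]$, so $\ker\mu$ is generated by $u$.

Let $v'=\ell^{-1}\otimes d^{1-\ell}$. Then $\mu(u'v')=1$, and so $uv+u'v'=1$ for some homogeneous $v\in\mathcal O$. Define $\eta_j:N_j[z^{-1}]\to N_{j+1}[z^{-1}]$ entrywise by
$$
\eta_0(c)=(c\otimes1)u'v',\qquad\eta_j=v\ \ \text{for odd $j$},\qquad\eta_j=v'\ \ \text{for even $j\geq2$}.
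$$
Since $u'\ker\mu=0$, the map $\eta_0$ is a bimodule map, and $\eta_0\mu$ is multiplication by $u'v'$. Thus all $\eta_j$ are bimodule maps of degree zero, and
$$
\partial\eta+\eta\partial=1.
$$
The complex $N$ is torsion-free over $R$, so it embeds into $N[z^{-1}]$. By periodicity and finite generation, there is $a\geq1$ with $z^a\eta(N)\subseteq N$.

\medskip
{\bf Step 3: an exact subcomplex.} Put
$$
J_0=U_0=z^{2a}B,\qquad J_j=z^a\partial N_{j+1},\qquad U_j=\eta(J_{j-1})+J_j\quad(j\geq1).
$$
These are graded sub-bimodules of $N$, because $J_j\subseteq z^aN_j$. Every $y\in J_j$ is a cycle, so $\partial\eta y=y$. Hence $\partial U_{j+1}=J_j$, and the cycles in $U_j$ are exactly the elements of $J_j$. Thus $U$ is an exact subcomplex of $N$.

For $j\geq1$ and $y\in N_j$ we have
$$
z^{2a}y=\eta(z^{2a}\partial y)+z^a\partial(z^a\eta y)\in\eta(J_{j-1})+J_j=U_j.
$$
Put $\Lambda=B/z^{2a}B$. Note that $z\in BfB$ by Lemma~\ref{cusp}. The quotient $\overline N=N/U$ is a complex of finite dimensional graded $\Lambda$-bimodules with $\overline N_0=\Lambda$, and $N\to\overline N$ is a quasi-isomorphism. The image of $\overline N_1$ in $\Lambda$ is the image of $BfB$. Up to raising degrees by $\omega$, we have $\overline N_{j+2}=\overline N_j$ for $j\geq2$ and $\partial_{j+2}=\partial_j$ for $j\geq3$.

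\medskip
{\bf Step 4: a left resolution.} For a finite dimensional graded $(B,\Lambda)$-bimodule $X$ put
$$
F^0X=B\otimes_\K X,\qquad X'=\ker(F^0X\to X),
$$
$$
F^1X=B\otimes_RX',\qquad F^2X=\ker(F^1X\to X').
$$
Here $R$ acts on $X'$ from the left. This gives an exact sequence of graded $(B,\Lambda)$-bimodules
$$
0\to F^2X\to F^1X\to F^0X\to X\to0,
$$
which depends additively and functorially on $X$. The $R$-module $X'$ is free of finite rank. So $F^0X$ and $F^1X$ are finitely generated free left $B$-modules. By Lemma~\ref{cusp}, $F^2X$ is finitely generated and projective.

Apply this resolution to $\overline N_j$ for all $j\geq1$ and pass to the total complex. Its terms are
$$
L_j=\bigoplus_{0\leq i\leq2,\ \ j-i\geq1}F^i\overline N_{j-i}\qquad(j\geq1).
$$
Complete it by $L_0=\Lambda$ and the map $F^0\overline N_1\to\overline N_1\to\Lambda$. We obtain a complex $L$ with a quasi-isomorphism $L\to\overline N$ which is the identity in degree $0$.

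Property (L1) holds by construction. Property (L2) follows from the periodicity of $\overline N$, with $s_0=s_1=0$ and $s_j=\sigma_{j-2}$ for $j\geq2$. Finally, the quasi-isomorphisms $L\to\overline N\leftarrow N$ remain quasi-isomorphisms after applying $P'\otimes_B-$, and they commute with the maps to $T$. So (L3) follows from (\ref{qis}). Lemma~\ref{key} is proved. \qed

\section{Algebras with a prescribed series}

We start with a standard observation, which gives the restrictions in Theorem~\ref{main2}.

\begin{lemma}\label{low}
Let $S$ be a one-dimensional module over a finite dimensional algebra $A$, and let $D=A_S$. The natural map $\Tor_i^A\to\Tor_i^D$ is bijective for $i=1$. For $i=2$ it is surjective, and its kernel is the image of $\Tor_2^A(T,D)$.
\end{lemma}

\begin{proof}
An extension of two $D$-modules is again a $D$-module. Hence $\Ext^1_A(X,S)=\Ext^1_D(X,S)$ for every finite dimensional $D$-module $X$. Dually, $\Tor_1^A(T,X)=\Tor_1^D(T,X)$. The case $X=S$ is the first assertion, and the case $X=D$ gives $\Tor_1^A(T,D)=0$. Now the sequence $0\to\rad D\to D\to S\to0$ yields an exact sequence
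$$
\Tor_2^A(T,D)\to\Tor_2^A\to\Tor_1^A(T,\rad D)\to0,
$$
whose third term is $\Tor_1^D(T,\rad D)=\Tor_2^D$.
\end{proof}

To get more loops we take the Segre product with a free algebra.

\begin{lemma}\label{segre}
For $m\geq1$ and $n\geq2$ there are a finite dimensional algebra $A'$ and a one-dimensional module $S$ such that
$$
A'_S=\K\langle x_1,\dots,x_m\rangle/(x_1,\dots,x_m)^n\qquad\text{and}\qquad\Tor_i^{A'}=0\ \ \text{for $i\geq3$}.
$$
\end{lemma}

\begin{proof}
Let $A$ and $S$ be as in Proposition~\ref{base}, and let $V=\K^m$. For a graded space $X$ put $X^V=\bigoplus_wX_w\otimes V^{\otimes w}$. With concatenation in the second factor, $A'=A^V$ is a finite dimensional algebra. Moreover, $X\mapsto X^V$ is an exact functor from graded $A$-modules to $A'$-modules. We place $S$ in degree $0$, so $S^V=S$.

If $X$ is a free $A$-module on one generator of degree $w\geq0$, then $X^V=A'\otimes_\K V^{\otimes w}$ is free. Hence the functor takes a graded projective resolution of $S$ to a projective resolution of $S$.

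For every graded ideal $\mathfrak a$ of $A$ we have $\mathfrak a^VX^V=(\mathfrak aX)^V$. Taking for $\mathfrak a$ the annihilator of $S$, we get $T\otimes_{A'}X^V=(T\otimes_AX)^V$. Therefore $\Tor_i^{A'}=(\Tor_i^A)^V$, which is zero for $i\geq3$.

The algebras $A$ and $A'$ have the same component of degree $0$, and we choose the primitive idempotent $e$ of $S$ there. Then $A'(1-e)A'=(A(1-e)A)^V$. Thus $A'_S=(\K[x]/(x^n))^V$, as required.
\end{proof}

The remaining adjustments use Proposition~\ref{les} only for bounded complexes.

\begin{lemma}\label{finite}
Let $\Lambda$ be a finite dimensional algebra, $S$ a one-dimensional module, and $e$ a primitive idempotent with $eS\neq0$. Let $X:\ \cdots\to X_1\to X_0=\Lambda e$ be a bounded complex of finitely generated projective modules with $(\partial X_1)S=0$. Let $\chi:X\to P$ be a lift of $\Lambda e\to S$ to a projective resolution of $S$, and put $\overline X=T\otimes_\Lambda(X/X_0)$.

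Then there is a finite dimensional algebra $A$ with a one-dimensional module $S$ such that $A_S=(\Lambda/(\partial X_1)\Lambda)_S$, and there is an exact sequence
$$
\cdots\to H_i(\overline X)\xrightarrow{\ \chi_*\ }\Tor_i^\Lambda\to\Tor_i^A\to H_{i-1}(\overline X)\xrightarrow{\ \chi_*\ }\cdots
$$
\end{lemma}

\begin{proof}
We have $T\otimes_\Lambda X=T\oplus\overline X$, so $\chi_*$ is defined. It does not depend on the lift or on the resolution, and we may assume $P_0=\Lambda e$.

Put $G_0=\Lambda$ and $G_j=X_j\otimes_\K e\Lambda$ for $j\geq1$. Let $\partial_1(y\otimes\lambda)=(\partial y)\lambda$ and $\partial_j=\partial\otimes1$ for $j\geq2$. This complex is admissible. Take $A=A(G)$. The formula for $A_S$ is (\ref{locq}).

Sending $y\in X_j$ to $y\otimes e\in X_j\otimes_\K eP_0$ for $j\geq1$, and identifying $X_0$ with $P_0$, gives a chain map $X\to G\otimes_\Lambda P$. Its composite with $\psi$ is a lift of $\Lambda e\to S$, which we take as $\chi$. The induced map
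$$
\overline X\to W\otimes_\Lambda P=\overline X\otimes_\K eP
$$
is a quasi-isomorphism, since $eP$ is a resolution of $eS=\K$. It identifies $\chi_*$ with $\theta_*$. Now apply Proposition~\ref{les}.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{main2}$]
The conditions on $h$ are necessary by Lemma~\ref{low}. For the converse we proceed in two steps.

First we find a finite dimensional algebra $\Lambda$ with
\begin{equation}\label{interm}
\Lambda_S\cong D\qquad\text{and}\qquad\Tor_i^\Lambda=0\ \ \text{for $i\geq3$}.
\end{equation}
If $D=\K$, take $\Lambda=\K$. Otherwise, let $m=m(D)$ and choose $n\geq2$ with $(\rad D)^n=0$. Let $A'$ be the algebra of Lemma~\ref{segre}. There is a surjection $A'_S\to D$. Choose $g_1,\dots,g_k\in eA'e$ whose images span its kernel. Apply Lemma~\ref{finite} to the two-term complex $(A'e)^k\to A'e$ given by right multiplications by the $g_i$. The resulting algebra $\Lambda$ has local quotient $D$. Since $\overline X$ is concentrated in degree $1$, the exact sequence gives (\ref{interm}).

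Next we adjust the series. Let $e$ now be a primitive idempotent of $\Lambda$ with $eS\neq0$. The kernel of $\Lambda e\to D$ is $\Lambda(1-e)\Lambda e$. So there is an exact sequence
$$
0\to\Omega\to X_1\to\Lambda e\to D\to0,
$$
where $X_1$ is a finite direct sum of copies of $\Lambda(1-e)$. Since $T\otimes_\Lambda X_1=0$, we have $\Tor_2^\Lambda(T,D)=T\otimes_\Lambda\Omega$. This space is spanned by the classes of elements of $e\Omega$. By Lemma~\ref{low}, its image in $\Tor_2^\Lambda$ has codimension $r(D)$.

Choose $y_1,\dots,y_s\in e\Omega$ whose classes map to a basis of this image. Put $X_2=(\Lambda e)^s$ and map it to $X_1$ by right multiplications by the $y_i$. The complex $X_2\to X_1\to\Lambda e$ embeds into a projective resolution of $D$, so $\chi$ may be taken to be the restriction of a lift of $D\to S$. Hence $\overline X=\K^s$ is concentrated in degree $2$, and $\chi_*$ is injective with cokernel of dimension $r(D)$ in $\Tor_2^\Lambda$.

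Finally, add to $X$ the following direct summands, on which both $\partial$ and $\chi$ are zero:
$$
(\Lambda e)^{h_2-r(D)}\ \ \text{in degree $1$},\qquad(\Lambda e)^{h_i}\ \ \text{in degree $i-1$, for each $i\geq3$}.
$$
Let $A$ be the algebra given by Lemma~\ref{finite}. Since $\partial X_1=\Lambda(1-e)\Lambda e$, we have $A_S=\Lambda_S\cong D$. The exact sequence, Lemma~\ref{low} and (\ref{interm}) give $\dim\Tor_i^A=h_i$ for all $i$.

It remains to identify the Yoneda algebra when $h=1+m(D)t+r(D)t^2$. The natural map $\Ext_D^*(S,S)\to\Ext_A^*(S,S)$ is an algebra homomorphism. By Lemma~\ref{low} it is injective in degrees $\leq2$, hence bijective there by comparison of dimensions. Its target vanishes in degrees $\geq3$. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{main1}$]
Take the algebra of Proposition~\ref{base} with $n=2$. Its local quotient is $D=\K[x]/(x^2)$, and $\Ext_D^*(\K,\K)=\K[\xi]$. The last assertion of Theorem~\ref{main2} gives $\Ext_A^*(S,S)\cong\K[\xi]/(\xi^3)$.
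\end{proof}

\subsection{Some remarks}

\noindent{\bf 1.} The algebra used for Theorem~\ref{main1} is graded and has twelve simple modules. Two of them come from $e_0Ae_0=\Lambda$, and ten from $A/Ae_0A=(Q/Qe_0)\otimes_\K\Lambda$, where $p=5$. We have not tried to minimize this number. The example does not conflict with \cite{ILP}: the minimal resolution of $S$ is infinite, but the projective cover of $S$ occurs only in its first three terms.

\medskip
\noindent{\bf 2.} The function $\rho$ in Corollary~\ref{list} is a classical one. The Golod--Shafarevich--Vinberg inequality \cite{GS,Vi} says that $r(D)>m(D)^2/4$ for every local algebra $D\neq\K$. On the other hand, there are finite dimensional quadratic algebras with $m$ generators and $\lfloor(m^2+m)/4\rfloor+1$ relations \cite{IS2}. Hence for $m\geq1$,
$$
m^2/4<\rho(m)\leq\lfloor(m^2+m)/4\rfloor+1.
$$
In particular, $\rho(1)=1$ and $\rho(2)=2$. So with one loop the only restriction on a polynomial series is $h_2\geq1$, and with two loops it is $h_2\geq2$.

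\medskip
\noindent{\bf 3.} If $D$ is a finite dimensional quadratic algebra, then $\Ext_D^*(\K,\K)$ agrees with the quadratic dual $D^!$ in degrees $\leq2$, see \cite{PP}. By Theorem~\ref{main2}, the truncation $D^!/D^!_{\geq3}$ is then the Yoneda algebra of a simple module over a finite dimensional algebra.

\medskip
\noindent{\bf 4.} Our construction gives no control over the extensions between the other simple modules, and it leaves the following cases open.

\begin{question}
Does Conjecture~$\ref{conj}$ hold for finite dimensional Koszul algebras? Does it hold for self-injective algebras?
\end{question}

The dual of a Koszul counterexample would be a Koszul algebra of finite global dimension with a nilpotent loop.

\small
\begin{thebibliography}{99}\itemsep=-1pt

\bibitem{BD} I.~Burban and Y.~Drozd, {\it Tilting on non-commutative rational projective curves}, Math. Ann. {\bf 351} (2011), 665--709.

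\bibitem{Ef} A.~Efimov, {\it Categorical smooth compactifications and generalized Hodge-to-de Rham degeneration}, Invent. Math. {\bf 222} (2020), 667--694.

\bibitem{GS} E.~Golod and I.~Shafarevich, {\it On the class field tower}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 28} (1964), 261--272.

\bibitem{GSZ} E.~Green, \O.~Solberg and D.~Zacharia, {\it Minimal projective resolutions}, Trans. Amer. Math. Soc. {\bf 353} (2001), 2915--2939.

\bibitem{Ig} K.~Igusa, {\it Notes on the no loops conjecture}, J. Pure Appl. Algebra {\bf 69} (1990), 161--176.

\bibitem{ILP} K.~Igusa, S.~Liu and C.~Paquette, {\it A proof of the strong no loop conjecture}, Adv. Math. {\bf 228} (2011), 2731--2742.

\bibitem{IS2} N.~Iyudu and S.~Shkarin, {\it Finite dimensional semigroup quadratic algebras with the minimal number of relations}, Monatsh. Math. {\bf 168} (2012), 239--252.

\bibitem{IS} N.~Iyudu and S.~Shkarin, {\it Two problems from the Polishchuk and Positselski book on quadratic algebras}, J. Noncommut. Geom. {\bf 12} (2018), 255--278.

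\bibitem{KY} M.~Kalck and D.~Yang, {\it Relative singularity categories I: Auslander resolutions}, Adv. Math. {\bf 301} (2016), 973--1021.

\bibitem{Le} H.~Lenzing, {\it Nilpotente Elemente in Ringen von endlicher globaler Dimension}, Math. Z. {\bf 108} (1969), 313--324.

\bibitem{LM} S.~Liu and J.-P.~Morin, {\it The strong no loop conjecture for special biserial algebras}, Proc. Amer. Math. Soc. {\bf 132} (2004), 3513--3523.

\bibitem{PP} A.~Polishchuk and L.~Positselski, {\it Quadratic algebras}, University Lecture Series {\bf 37}, Amer. Math. Soc., 2005.

\bibitem{Vi} E.~Vinberg, {\it On the theorem concerning the infinite-dimensionality of an associative algebra}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 29} (1965), 209--214.

\end{thebibliography}

\end{document}
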